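\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Pr{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\def\lra{\leftrightarrow}
\def\off{\text{ off }}
\def\Cc{{\mathcal C}}
\def\Ec{{\mathcal E}}
\def\Lf{{\mathsf L}}
\def\Rf{{\mathsf R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\setlist[enumerate]{label=\itshape\alph*),topsep=3pt,itemsep=3pt,parsep=1pt}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{df}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\newtheorem*{keywords}{Keywords}

\begin{document}

\title{Threshold windows in high-dimensional percolation:\\
When is a box crossed, and when is a torus wrapped?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
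Let the edges of $\Z^d$ open at independent uniform times. For $d\ge11$, and for every $d>6$ in
which the critical two-point function has its mean-field asymptotics, we find the limit law of the
time at which a box of side $n$ is first crossed. This time lies $(c+o(1))(\log n)^2/n^2$ below
$p_c$, fluctuates on the scale $(\log n)/n^2$, and has a reverse Gumbel limit. This proves the
shape of the window conjectured by Pete and corrects both of the conjectured scales. We also find
the limit law of the time at which a torus of side $n$ first carries a non-contractible open
cycle. Here the window has width $n^{-2}$, the limit is given by an explicit formula, and its tail
is a stretched exponential. This gives a natural example of the kind asked for by Ahlberg and Steif.

\begin{keywords}
Sharp thresholds; high-dimensional percolation; finite-size scaling; Gumbel distribution; wrapping
probability
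\end{keywords}
\end{abstract}

\section{Introduction}

A monotone property of many independent bits tends to appear abruptly as the density of ones is
raised. General results on the width of this transition go back to Russo~\cite{Russo} and to
Friedgut and Kalai~\cite{FK}. Ahlberg and Steif~\cite{AS} proposed to study its shape. Give the
bits independent uniform labels in $[0,1]$, call a bit open at level $p$ if its label is at most
$p$, and let $T(f)$ be the lowest level at which the monotone Boolean function $f$ equals~$1$. Then
\[
\Pr\big(T(f)\le p\big)=\Pr_p(f=1),
\]
so a limit law for $a_n(T(f_n)-b_n)$ describes the whole threshold window of $(f_n)_{n\ge1}$.

Several such laws are computed in~\cite{AS}. Planar percolation crossings are treated in an
appendix by Pete, on the basis of~\cite{GPS}. That appendix ends with a conjecture for crossings in
more than six dimensions and with predictions for the torus. The main text asks whether a natural
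function can have a limit law with a tail heavier than exponential. We address these problems here.

We consider nearest-neighbour bond percolation on $\Z^d$, with critical value $p_c$ and two-point
function $\tau_p(x)=\Pr_p(0\lra x)$. For $\mu\ge0$ let
\[
G_\mu(x)=\int_0^\infty(4\pi s)^{-d/2}\,e^{-\mu s-|x|^2/4s}\,ds
\]
be the Green function of $-\Delta+\mu$ on $\R^d$, so that $G_0$ is a multiple of $|x|^{2-d}$. Our
standing assumption is that
\begin{equation}\label{A}
d>6\quad\text{and}\quad\tau_{p_c}(x)\sim A\,G_0(x)\ \text{ as }|x|\to\infty,\text{ for some }A\in(0,\infty).
\tag{A}
\end{equation}
This holds for all $d\ge11$, by Hara~\cite{Hara08} and Fitzner and van der Hofstad~\cite{FH}, so our
results are unconditional in that range. For $7\le d\le10$ they are conditional on~\eqref{A}.

One lattice-dependent constant $K\in(0,\infty)$ enters the statements. It is defined
in~\eqref{eq:K}, and the inverse correlation length is asymptotic to $\sqrt{K(p_c-p)}$ as
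$p\uparrow p_c$.

\begin{notation}
We abbreviate $T(f_n)$ to $T_n$. Paths are self-avoiding, and ``disjoint'' means edge-disjoint.
\end{notation}

\subsection{Limiting behavior for crossings of a box}

Let $Q_n=\{0,\dots,n\}^d$, with opposite faces $\Lf=Q_n\cap\{x_1=0\}$ and $\Rf=Q_n\cap\{x_1=n\}$. A
\emph{crossing} is an open path in $Q_n$ from $\Lf$ to $\Rf$ that meets these faces only at its
endpoints. Aizenman~\cite{Aiz} showed that in high dimensions there are many crossings at $p_c$,
and their number is now known to be governed by the power $n^{d-6}$, see also~\cite{CHS}. The
threshold window therefore lies below $p_c$. Our main result determines its position, width and
shape.

\begin{thm}\label{thm:box}
Assume~\eqref{A}, and let $f_n$ indicate that $Q_n$ has a crossing. Define $b_n$ by
$\Pr_{b_n}(f_n=0)=1/e$, and let
\[
a_n=\frac{K\,n^2}{2(d-6)\log n}.
\]
Then the following hold as $n\to\infty$.
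\begin{enumerate}
\item $\displaystyle p_c-b_n\sim\frac{(d-6)^2}{K}\cdot\frac{(\log n)^2}{n^2}$.
\item For every $x\in\R$ we have $\Pr\big(a_n(T_n-b_n)\le x\big)\to1-\exp(-e^x)$.
\item At level $b_n+x/a_n$, the maximal number of disjoint crossings converges in distribution to
a Poisson variable with mean $e^x$.
\end{enumerate}
\end{thm}

\begin{remark}
Pete's conjecture~\cite[Appendix]{AS} predicts a Poisson number of crossings, an exponential lower
tail and a doubly exponential upper tail. Parts~\emph{b)} and~\emph{c)} confirm this. It also places
the window at distance of order $(\log n)/n^2$ from $p_c$ and gives it width $n^{-2}$. Both of these
are too small by a factor $\log n$. The bound on the width proved there is $O(n^{-2/3})$.
\end{remark}

The discrepancy arises because lowering $p_c$ by $\lambda/n^2$ suppresses an arm of length $n$ by
$e^{-\Theta(\sqrt\lambda)}$, and not by $e^{-\Theta(\lambda)}$. This was proved by Hutchcroft,
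Michta and Slade~\cite{HMS} and by Chatterjee, Hanson and Sosoe~\cite{CHS}, and it suggests the
order of magnitude in part~\emph{a)}. These estimates have unspecified constants in the exponent.
Within the window they therefore control the mean number of crossings only up to a power of $n$.

Our own direct estimates lose a factor $n^{o(1)}$, which is still too much for part~\emph{b)}. The
main idea is that such estimates, once known over a whole range of $p$, force the number of pivotal
edges to concentrate. A crossing with too few pivotals would survive a decrease of $p$ too often,
and one with too many would become too likely after an increase. Russo's formula then gives a
differential equation whose solution is the reverse Gumbel law.

\subsection{Limiting behavior for wrapping a torus}

A cycle in the torus $(\Z/n\Z)^d$ \emph{wraps} if its lift to $\Z^d$ is not closed. The existence of
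an open wrapping cycle is a monotone and transitive function of the edges. The appendix
of~\cite{AS} predicts that its window has width $n^{-d/3}$, like that of the largest cluster, and
that sub-exponential tails are unlikely on the torus. We find otherwise.

\begin{thm}\label{thm:torus}
Assume~\eqref{A}, and let $f_n$ indicate that $(\Z/n\Z)^d$ has an open wrapping cycle.
\begin{enumerate}
\item $Kn^2(p_c-T_n)$ converges in distribution to a positive random variable $Y$ with
\[
\Pr(Y\le\mu)=\exp\bigg(-\frac12\int_0^\infty\frac{e^{-\mu s}}{(4\pi s)^{d/2}}
\sum_{z\in\Z^d\setminus\{0\}}e^{-|z|^2/4s}\,\frac{ds}{s}\bigg),\qquad\mu>0.
\]
\item As $\mu\to\infty$,
\[
\Pr(Y>\mu)\sim d\,(2\pi)^{-(d-1)/2}\,\mu^{(d-1)/4}\,e^{-\sqrt\mu}.
\]
As $\mu\downarrow0$, $\Pr(Y\le\mu)$ is asymptotic to a positive multiple of $\sqrt\mu$.
\end{enumerate}
\end{thm}

\begin{remark}
The expression in part~\emph{a)} is the probability that a massive Brownian loop soup of intensity
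$1/2$ on the unit torus has no non-contractible loop. This agrees with the picture that Carpenter
and Werner~\cite{CW} proposed for large loops at $p_c$, although loop soups play no part in our
proof. Long cycles in the largest critical clusters of the torus were studied in~\cite{HS}.
Regarding the question of Ahlberg and Steif, we note that heavy tails can also be read off from
classical results on the complete graph~\cite{JKLP}. Part~\emph{b)} gives a lattice example.
\end{remark}

Section~\ref{s.twopoint} contains the estimates on which both theorems rest.
Theorem~\ref{thm:box} is proved in Section~\ref{s.box} and Theorem~\ref{thm:torus} in
Section~\ref{s.torus}.

One question remains open even under~\eqref{A}. The error in part~\emph{a)} of
Theorem~\ref{thm:box} may be larger than the window. What are the further terms in the expansion of
$b_n$, down to the order $1/a_n$?

\section{Near-critical connection probabilities}\label{s.twopoint}

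\subsection{Tools}

We write $|x|$ for the Euclidean norm, $\jb x=\max(|x|,1)$ and $B_r=[-r,r]^d\cap\Z^d$. A connection
\emph{off} $S$ uses no vertex of $S$. Let $J$ be the uniform distribution on the neighbours of~$0$,
let $\chi(p)=\sum_x\tau_p(x)$, and let $\alpha_p(r)$ be the probability that $0$ is connected to a
vertex at distance at least $r$. The Harris, BK and tree-graph inequalities are used
freely~\cite{Grimmett}.

We use three further results, each valid under~\eqref{A}. The first two, from
\cite[Theorem~1.1]{HMS} and~\cite{KN}, state that for $p\le p_c$
\begin{align}
\tau_p(x)&\le C\jb x^{2-d}e^{-c\sqrt{p_c-p}\,|x|},\label{eq:HMS}\\
\alpha_p(r)&\le Cr^{-2}.\label{eq:KN}
\end{align}
The third is the construction of the incipient infinite cluster by Chatterjee, Chinmay, Hanson and
Sosoe~\cite[Theorem~1.1]{CCHS}. There is a probability measure $\nu$ such that, for every cylinder
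event $F$,
\begin{equation}\label{eq:IIC}
\Pr_{p_c}(F\mid0\lra V\off U)\to\nu(F)\quad\text{as }M\to\infty,
\end{equation}
uniformly over sets $U,V\subseteq\Z^d\setminus B_M$ for which the conditioning is possible. In
particular, $\nu$ is invariant under the lattice symmetries that fix $0$.

Since $d>6$, summing~\eqref{eq:HMS} gives $\chi(p)\le C/(p_c-p)$ and
\begin{equation}\label{eq:conv}
\tau_p^{*k}(x)\le C\jb x^{2k-d}e^{-c\sqrt{p_c-p}\,|x|},\qquad k=1,2,3.
\end{equation}
We put $\Theta_p=\tau_p*J*\tau_p$, which obeys~\eqref{eq:conv} with $k=2$. Finally, let
$\tau_p^{[r]}(x)$ be the probability that $0$ and $x$ are joined by an open path of diameter at
least $r$. By~\eqref{eq:KN}, \eqref{eq:conv} and dominated convergence,
\[
\nabla_r:=\max_{|v|\le1}\big(\tau^{[r]}_{p_c}*\tau_{p_c}*\tau_{p_c}\big)(v)\to0\quad\text{as }r\to\infty.
\]

\subsection{The two ends of a long connection}

For a finite set $S$, let $\psi(S)=\nu(0\lra\infty\off S)$. The next lemma says that the two ends of
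a long connection are asymptotically independent. At $p_c$, estimates of this kind appear
in~\cite{CCHS2} and in the work of Blanc-Renaudie and Hutchcroft~\cite{BH}, who also suggest
deriving them from~\eqref{eq:IIC}.

\begin{lma}\label{lma:ends}
Let $F$ be a cylinder event and $S$ a finite set. As $|x|\to\infty$ and $p\to p_c$ with $p\le p_c$,
at any relative speed,
\[
\Pr_p(F,\ 0\lra x\off x+S)=\big(\nu(F)\psi(S)+o(1)\big)\,\tau_p(x).
\]
\end{lma}

\begin{proof}
We first show that for any two cylinder events $F$ and $F'$,
\begin{equation}\label{eq:twoends}
\Pr_p(F,\ 0\lra x,\ x+F')=\big(\nu(F)\nu(F')+o(1)\big)\,\tau_p(x).
\end{equation}
Fix $M<M'$ and let $x$ be far from $B_{M'}$. Let $U$ be the cluster of $x$ in $\Z^d\setminus B_M$,
and let $V$ be the set of vertices of $B_M$ joined to $U$ by an open edge. Condition on $U$, on the
edges touching $U$, and on the edges not contained in $B_{M'}$. This determines $V$ and whether
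$x+F'$ occurs, and it leaves the remaining edges independent. Let $E$ be the event that $0\lra V$
off $U\cup B_{M'}^c$.

Let $\delta>0$. If $M$ is large, and $p$ is close to $p_c$ depending on $M'$, then
by~\eqref{eq:IIC} the conditional probability of $F$ given $E$ is within $\delta$ of $\nu(F)$. The
change from $p_c$ to $p$ is harmless since only edges of $B_{M'}$ are involved. Now $E$ implies
$0\lra x$. If $0\lra x$ and $E$ fails, then $0\lra B_{M'}^c$ and $x\lra B_M$ occur disjointly. By
the BK and Harris inequalities this has probability at most $C_M\alpha_{p_c}(M')\tau_p(x)$. Taking
$M'$ large, we may therefore replace $F$ by the factor $\nu(F)$ on the left of~\eqref{eq:twoends},
with an error $o(\tau_p(x))$. The same argument at $x$ then replaces $x+F'$ by $\nu(F')$.

Now take $F'=\{0\lra B_R^c\off S\}$ with $R$ large. A connection from $0$ to $x$ off $x+S$ implies
$x+F'$. Conversely, suppose that $0\lra x$ and $x+F'$ occur without such a connection. Then the
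cluster of $x$ off $x+S$ reaches distance $R$, and $0$ is connected to $x+S$ disjointly from this
cluster. This has probability at most $C_S\alpha_{p_c}(R)\tau_p(x)$. Let $R\to\infty$.
\end{proof}

Let $S_r$ be the cluster of $0$ in the configuration restricted to $B_r$, and let $e_1$ be the
first unit vector. The numbers $\kappa_r=\int\psi(S_r-e_1)\,d\nu$ decrease in $r$. We define
\begin{equation}\label{eq:K}
\kappa=\lim_{r\to\infty}\kappa_r,\qquad\beta=\frac{2d\kappa}{1-p_c},\qquad K=A\beta.
\end{equation}

\subsection{A resolvent identity}

The following proposition says that $\tau_q-\tau_p$ is close to $\beta(q-p)\,\tau_p*\tau_q$.

\begin{prop}\label{prop:res}
For every $\delta>0$ there is $p_0<p_c$ such that, for $p_0\le p<q\le p_c$,
\begin{align}
(1-\delta)\,\tau_q&\le\tau_p+(q-p)(\beta+\delta)\,\tau_p*J*\tau_q,\label{eq:up}\\
(1+\delta)\,\tau_q&\ge\tau_p+(q-p)\,\tau_p*\big((\beta-\delta)J-\theta\big)*\tau_q\label{eq:low}
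\end{align}
pointwise on $\Z^d$. Here $\theta$ is a nonnegative function satisfying
\begin{equation}\label{eq:theta}
\theta(s)\le\delta\jb s^{-d-1/4}\qquad\text{and}\qquad
\theta\le C\,\Theta_q\cdot\big(\tau_q+(q-p)\Theta_q\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\Cc$ be the cluster of $0$ at level $p$. Let $N$ count the pairs of neighbours $u\in\Cc$,
$v\notin\Cc$ such that, at level $q$, the edge $uv$ is open and $v\lra x$ off $\Cc$. Then
$\tau_q(x)-\tau_p(x)=\Pr(N\ge1)$, and this lies between $\E N-\E[N(N-1)]$ and $\E N$. Given $\Cc$,
its boundary edges are open at level $q$ independently with probability $h=(q-p)/(1-p)$. Hence
\[
\E N=h\sum_{(u,v)}\pi(u,v),
\]
where the sum is over ordered pairs of neighbours. Here $\pi(u,v)$ is the probability, for
independent configurations $\omega\sim\Pr_p$ and $\omega'\sim\Pr_q$, that $0\lra u$ in $\omega$ and
that $v\lra x$ in $\omega'$ off the $\omega$-cluster of $u$.

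Define $\pi_r\ge\pi$ in the same way, using the $\omega$-cluster of $u$ within $u+B_r$. By
Lemma~\ref{lma:ends}, applied in $\omega$ and in $\omega'$,
\[
\pi_r(u,v)=(\kappa_r+o(1))\,\tau_p(u)\tau_q(x-v)
\]
when $|u|$ and $|x-v|$ are large and $p$ is close to $p_c$. Always
$\pi_r(u,v)\le\tau_p(u)\tau_q(x-v)$. By the Harris inequality, the sum of this product over pairs
with $|u|\le M$ or $|x-v|\le M$ is at most $C_M\tau_q(x)$. Choose $r$, then $M$, and then $p_0$,
in particular so that $hC_M\le\delta$. This gives~\eqref{eq:up}. It also gives~\eqref{eq:low}, once
the two errors $\pi_r-\pi$ and $\E[N(N-1)]$ have been bounded.

On the event measured by $\pi_r-\pi$, an $\omega'$-open path from $v$ to $x$ passes through a vertex
$y$ that is $\omega$-connected to $u$, but not within $u+B_r$. So there are disjoint $\omega$-open
paths from some vertex $w$ to $0$, $u$ and $y$, and one of the last two has diameter at least $r/2$.
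The BK inequality gives $\sum(\pi_r-\pi)\le2d\,(\tau_p*\theta_1*\tau_q)(x)$, where
\[
\theta_1=\tau_p\cdot\big(\tau_p^{[r/2]}*J*\tau_q\big)+\tau_p^{[r/2]}\cdot\big(\tau_p*J*\tau_q\big).
\]
We have both $\theta_1(s)\le2\nabla_{r/2}$ and $\theta_1(s)\le C\jb s^{6-2d}\le C\jb s^{-d-1}$.

The tree-graph inequality, applied at level $p$ to $0,u,u'$ and at level $q$ to $v,v',x$, gives
\[
\E[N(N-1)]\le(2d)^2h\,(\tau_p*\theta_2*\tau_q)(x),\qquad\theta_2=h\,(\tau_p*J*\tau_q)^2.
\]
Put $\eps=p_c-p$. By~\eqref{eq:HMS},
$(\tau_p*J*\tau_q)(s)\le C\min\big(\jb s^{4-d},\eps^{-1}\jb s^{2-d}\big)$, and so
\[
\theta_2(s)\le C\eps\jb s^{8-2d}\big(\eps\jb s^2\big)^{-3/4}\le C\eps^{1/4}\jb s^{-d-1/2}.
\]
Thus $\theta=C(\theta_1+\theta_2)$ satisfies~\eqref{eq:low} and~\eqref{eq:theta} when $r$ is large
and $p_0$ is close to $p_c$.
\end{proof}

\subsection{Decay of the two-point function}

In sufficiently high dimensions, the lace expansion gives sharper information than the next
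proposition; see Hara~\cite{Hara90} and Liu and Slade~\cite{LS}. We include a proof because we work
under~\eqref{A} alone, and because Theorem~\ref{thm:torus} depends on the relation~\eqref{eq:K}
between the constants.

\begin{prop}\label{prop:decay}
We have $K>0$. With $m=m(p)=\sqrt{K(p_c-p)}$, the following hold.
\begin{enumerate}
\item As $p\uparrow p_c$, $\tau_p(x)\sim A\,G_{m^2}(x)$, uniformly for $m|x|$ in compact subsets of
$(0,\infty)$.
\item For every $\zeta>0$ and all $p$ close enough to $p_c$,
\[
\sum_x\tau_p(x)e^{(1-\zeta)m|x|}\le C_\zeta m^{-2}.
\]
\item For every $\zeta>0$, all $p$ close enough to $p_c$ and all $r\ge C_\zeta/m$,
\[
\sum_{x:\,x_1\ge r}\tau_p(x)\ge m^{-2}e^{-(1+\zeta)mr}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{a)} Let $\eps=p_c-p$ and $g_\eps(x)=\eps^{1-d/2}\tau_p(\lfloor x/\sqrt\eps\rfloor)$ for
$x\in\R^d$. By~\eqref{eq:HMS}, $g_\eps(x)\le C|x|^{2-d}e^{-c|x|}$. Hence every sequence $\eps\to0$
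has a subsequence along which $g_\eps$ converges weakly in $L^1$ to some $g$. Apply
Proposition~\ref{prop:res} with $q=p_c$, and note that
$(\tau_p*\theta*\tau_{p_c})(x)\le C\delta\jb x^{4-d}$. Together with~\eqref{A}, this gives
\[
g_\eps=AG_0-K\,G_0*g_\eps+o(1)
\]
locally uniformly on $\R^d\setminus\{0\}$. The right side converges locally uniformly there, because
$g_\eps$ converges weakly and is bounded away from the origin. So $g_\eps\to g$ locally uniformly,
and $g=AG_0-KG_0*g$. As $g$ is integrable and $G_0$ is not, $K>0$. Applying the Laplacian gives
$(-\Delta+K)g=A\delta_0$, whence $g=AG_K$.

For the other two parts we call the parameter $q$ and write $m=m(q)$. For a fixed $\Lambda>1$,
define $p<q$ by $m(p)^2=\Lambda m^2$. By part~\emph{a)}, after space is scaled by $m$, the measure
with weights $\beta(q-p)\tau_p$ converges to the one with density $(\Lambda-1)G_\Lambda$. Moreover,
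\begin{equation}\label{eq:laplace}
\int(\Lambda-1)G_\Lambda(y)e^{\sigma\cdot y}\,dy=\frac{\Lambda-1}{\Lambda-|\sigma|^2},
\qquad|\sigma|^2<\Lambda.
\end{equation}

\emph{b)} Fix $|\sigma|<1$. Take $\Lambda$ so large that~\eqref{eq:HMS} permits dominated
convergence against the weight $e^{m\sigma\cdot x}$. The right side of~\eqref{eq:laplace} is less
than $1$. So if $\delta$ is small and $q$ is close to $p_c$, the kernel
\[
k=(1-\delta)^{-1}(q-p)(\beta+\delta)\,\tau_p*J
\]
satisfies $\sum_xk(x)\le\sum_xk(x)e^{m\sigma\cdot x}\le1-c_\sigma$ for some $c_\sigma>0$. The first
inequality holds by symmetry. Iterating~\eqref{eq:up} gives
$\tau_q\le(1-\delta)^{-1}\sum_{j\ge0}k^{*j}*\tau_p$, and therefore
$\sum_x\tau_q(x)e^{m\sigma\cdot x}\le C_\sigma m^{-2}$. Finally, $e^{(1-\zeta)m|x|}$ is bounded by a
finite sum of such weights.

We record a consequence. By~\eqref{eq:conv} there is $c_1\in(0,1)$ such that
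$\Theta_q(s)\le Cm^{d-4}e^{-2c_1m|s|}$ for $|s|\ge1/m$. Together with part~\emph{b)}, this yields
\begin{equation}\label{eq:tail}
\sum_{|s|\ge1/m}\Theta_q(s)\big(\tau_q(s)+m^2\Theta_q(s)\big)e^{(1+c_1)m|s|}\le Cm^{d-6}.
\end{equation}
Since $\sum_{|s|\le1/m}\jb s^{8-2d}\le C/m$, it follows that
\begin{equation}\label{eq:bubble}
\sum_s\Theta_q(s)^2e^{m|s|}\le C/m.
\end{equation}

\emph{c)} Let $\zeta$ be small and take $\Lambda=2$. Put $L=(1+c_1)m$ and, for $j\in\Z$,
\[
w(j)=\min\big(1,e^{L(j-r)}\big),\qquad\phi(j)=\sum_x\tau_q(x)\,w(j+x_1).
\]
Then $e^{-L|i|}\le\phi(j+i)/\phi(j)\le e^{L|i|}$. By~\eqref{eq:theta} and~\eqref{eq:tail}, we have
$\sum_s\theta(s)e^{L|s|}\le C\delta$ for $q$ close to $p_c$. Summing~\eqref{eq:low} against
$w(j+x_1)$ therefore gives
\[
(1+\delta)\,\phi(j)\ge(q-p)(\beta-C\delta)\sum_y\tau_p(y)\,\phi(j+y_1).
\]
The integral~\eqref{eq:laplace} exceeds $1$ for $\sigma=(1+\zeta)e_1$. So for large $R$ and small
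$\delta$, the function $\tilde\phi(j)=e^{-(1+\zeta)mj}\phi(j)$ satisfies
$\tilde\phi(j)\ge\E\,\tilde\phi(j+Z_1)$, where the law of $Z\in\Z^d$ is proportional to
$\tau_p(y)e^{(1+\zeta)my_1}$ on $\{|y|\le R/m\}$.

The random walk with steps $Z_1$ has positive drift. Stop it when it first reaches $[r,\infty)$,
where $\phi\ge\chi(q)/2\ge cm^{-2}$. The optional stopping theorem for nonnegative supermartingales
gives $\phi(0)\ge c_\zeta m^{-2}e^{-(1+\zeta)mr}$. By part~\emph{b)}, the terms of $\phi(0)$ with
$x_1\le(1-3\zeta/c_1)r$ contribute at most $C_\zeta m^{-2}e^{-(1+2\zeta)mr}$. For large $mr$ the
other terms thus make up at least half of $\phi(0)$. The claim follows on renaming $r$ and $\zeta$.
\end{proof}

\section{Crossings of a box}\label{s.box}

In this section we prove Theorem~\ref{thm:box}. Put $t_0=d-6$ and
\[
p(t)=p_c-\frac1K\Big(\frac{t\log n}{n}\Big)^2,\qquad\text{so that}\quad e^{-m(p(t))\,r}=n^{-tr/n}.
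\]
We work at level $p=p(t)$, where $t$ may depend on $n$ but converges to a positive limit. We drop
$p$ from the notation when no confusion can arise. An event is \emph{negligible} if its probability
decays faster than every power of $n$.

\subsection{Arms and tripods}

\begin{df}
A {\bf tripod} of size $\rho$ consists of a vertex $u\in B_{3n}$ and three disjoint open paths from
$u$, possibly trivial, that reach distances $r_1,r_2,r_3$ from $u$ with $r_1+r_2+r_3\ge\rho n$.
\end{df}

\begin{lma}\label{lma:tripod}
Fix $\rho>0$ and $\zeta>0$.
\begin{enumerate}
\item $\alpha(\rho n)\le n^{-2-t\rho+o(1)}$.
\item A tripod of size $\rho$ exists with probability at most $n^{t_0-t\rho+o(1)}$.
\item Let $R\ge1$. It is a negligible event that some open path starts in $Q_n$, has at least
$R^2n^\zeta$ edges, and stays within distance $R$ of its starting point.
\end{enumerate}
\end{lma}

By monotonicity, part~\emph{a)} holds uniformly for $\rho$ in compact subsets of $(0,\infty)$.

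\begin{proof}
For the first two parts we take $\zeta$ small and let it tend to $0$ at the end. Mark each edge
independently with probability $h=n^{-2+\zeta}$. The unmarked open edges form percolation at a level
below $p_c-ch$. So by~\eqref{eq:HMS}, outside a negligible event, every open path in $B_{n^2}$ of
diameter at least $n^{1-\zeta/3}$ contains a marked edge.

\emph{a)} A path from $0$ to distance $\rho n$ then has a marked edge in the shell with radii
$(\rho-2\zeta)n$ and $(\rho-\zeta)n$. By the BK inequality, \eqref{eq:KN} and
Proposition~\ref{prop:decay}\,\emph{b)}, this has probability at most
\[
Ch\,\alpha(\zeta n)\sum_{|u|\ge(\rho-2\zeta)n}\tau(u)\le C_\zeta\,n^{-2+\zeta-t(1-\zeta)(\rho-2\zeta)}.
\]

\emph{b)} Cap each $r_i$ at $\rho n$ and round it down to a multiple of $\zeta n$. This leaves
boundedly many triples, each with sum at least $(\rho-3\zeta)n$. If all three entries are positive,
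the probability is at most $Cn^d\alpha(r_1)\alpha(r_2)\alpha(r_3)$, and part~\emph{a)} applies.

If only $r_1$ and $r_2$ are positive, follow the first path to its first marked edge, which lies
within distance $o(n)$ of $u$. From the endpoints of this edge there are disjoint connections to
distances $r_1-o(n)$ and $r_2-o(n)$. This has probability at most
$Cn^dh\,\alpha(r_1-o(n))\,\alpha(r_2-o(n))$, and again part~\emph{a)} applies. If only $r_1$ is
positive, split the path at its first vertex at distance at least $r_1/2$ from $u$, and argue as in
the previous case.

\emph{c)} On such a path one can choose $j$ vertices, in order, in at least
$\binom{\lceil R^2n^\zeta\rceil}{j}\ge c_j(R^2n^\zeta)^j$ ways. By the BK inequality the expected
total number of such choices is at most
$(n+1)^d\big(\sum_{|x|\le2R}\tau(x)\big)^j\le(n+1)^d(CR^2)^j$. Apply Markov's inequality with $j$
large.
\end{proof}

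The absence of large tripods makes crossings straight and thin. By \emph{lateral distance} we mean
distance in the last $d-1$ coordinates. Let $0<\eta<1$ and suppose that there is no tripod of size
$\sqrt{1+\eta^2}$. Then:
\begin{enumerate}[label=(\roman*)]
\item An open path from a vertex $x\in B_n$ with $x_1\le0$ to the hyperplane $\{x_1=n\}$ stays,
until it hits this hyperplane, within lateral distance $\eta n$ of $x$.
\item An open path that starts on a crossing, and is disjoint from it, stays within distance
$\eta n$ of its starting point.
\end{enumerate}
Claim (ii) is immediate. For (i), suppose that $u$ is a vertex at which the claim fails. If
$|u-x|\ge2n$, there is a tripod of size $2$ at $x$. Otherwise $u\in B_{3n}$, and the two parts of
the path form a tripod at $u$ with $|u-x|+(n-u_1)\ge n\sqrt{1+\eta^2}$.

\subsection{Proof of part \emph{a)}}

A crossing is a tripod of size $1$. So $\Pr_{p(t)}(f_n=1)\to0$ for fixed $t>t_0$.

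Next fix $t<t_0$, so close to $t_0$ that with probability tending to one, (i) holds for $\eta=1/4$.
Let $S\subseteq\{x_1\le0\}$ be a cube of side $\lfloor n/\log n\rfloor$ that contains a central
vertex of $\Lf$. Let $X$ be the number of pairs $(x,y)$ with $x\in S$, $y_1\ge n$ and $x\lra y$ in
$\Z^d$. By Proposition~\ref{prop:decay}\,\emph{c)},
\[
\E X\ge n^{d+2-t-o(1)}.
\]
By the BK inequality, the variance of $X$ is at most the expected number of couples of such pairs
that lie in a single cluster. The tree-graph inequality bounds this by three diagrams with five
lines each. In each diagram the lines leading from $x$ to $y$ have total length at least $n$. So
Proposition~\ref{prop:decay}\,\emph{b)} gives, for every $\zeta>0$,
\[
\operatorname{Var}X\le3|S|\,(C_\zeta m^{-2})^5e^{-(1-\zeta)mn}.
\]
Hence $\operatorname{Var}X\le n^{d+10-t+o(1)}$ and
$\operatorname{Var}X/(\E X)^2\le n^{t-t_0+o(1)}\to0$. If $X>0$ and (i) holds, the connecting path
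contains a crossing of $Q_n$. Thus $\Pr_{p(t)}(f_n=1)\to1$, and by monotonicity this extends to all
$t<t_0$.

We say that a sequence $p=p_n$ is \emph{in the window} if
\[
\lambda(p):=-\log\Pr_p(f_n=0)
\]
is bounded away from $0$ and $\infty$. We have shown that any such sequence has the form $p(t)$ with
$t\to t_0$. For $p=b_n$ this is part~\emph{a)}. It also follows that in the window, for each fixed
$\eta$, both (i) and (ii) hold with probability tending to one.

\subsection{The number of crossings}

Let $D$ be the maximal number of disjoint crossings.

\begin{lma}\label{lma:poisson}
For $p$ in the window, the total variation distance between the law of $D$ and the Poisson law with
mean $\lambda(p)$ tends to $0$.
\end{lma}

\begin{proof}
Fix an integer $k$ and a small $\eta>0$. Cut each lateral direction into $k$ intervals of
$\lfloor(n+1)/k\rfloor$ points and a remainder of fewer than $k$ points. This gives $k^{d-1}$
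disjoint congruent tubes joining $\Lf$ to $\Rf$. Let $D_i$ be the maximal number of disjoint
crossings inside the $i$th tube.

If (i) holds, a crossing that is not contained in a tube lies in one of at most $dk$ walls of the
form $Q_n\cap\{a\le x_j\le a+5\eta n\}$. The box contains at least $1/(10\eta)$ disjoint translates
of each wall, so by independence each wall is crossed with probability at most $10\eta\lambda(p)$.
As $\eta$ is arbitrary, $\Pr(D\ne\sum_iD_i)\to0$.

The $D_i$ are independent and identically distributed. With $\pi=\Pr(D_1\ge1)$, we get
$(1-\pi)^{k^{d-1}}=e^{-\lambda(p)}+o(1)$, and so $k^{d-1}\pi=\lambda(p)+O(k^{1-d})+o(1)$. By the BK
inequality, $\Pr(D_1\ge2)\le\pi^2$. The distance in question is therefore $O(k^{1-d})+o(1)$. Let
$k\to\infty$.
\end{proof}

\subsection{The number of pivotal edges}

Let $\ell$ be the number of open edges that are pivotal for $f_n$, and put $\ell_n=p_ca_n$, which is
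of order $n^2/\log n$. All crossings traverse the pivotal edges in the same order and direction. By
Menger's theorem, $\ell\ge1$ if and only if $D=1$. The following is the main step of the proof.

\begin{prop}\label{prop:piv}
For $p$ in the window and every $\delta\in(0,1)$,
\begin{enumerate}
\item $\Pr\big(1\le\ell\le(1-\delta)\ell_n\big)\to0$;
\item $\E\big[\ell;\ \ell\ge(1+\delta)\ell_n\big]=o(\ell_n)$.
\end{enumerate}
\end{prop}

Both parts compare $p=p(t)$, where $t\to t_0$, with a second level. From the definitions of $p(t)$
and $a_n$, for each fixed $s>-t_0$,
\begin{equation}\label{eq:tilt}
\big(p(t)/p(t+s)\big)^{\ell_n}=n^{s+s^2/(2t_0)+o(1)}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:piv}\,a)]
Fix small $s,\eta>0$ and let $p'=p(t+s)$. Call an edge \emph{central} if it is at distance at least
$3\eta n$ from $\Lf\cup\Rf$. Mark the central edges independently with probability
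$h=1-p'/p\le n^{-2+o(1)}$. Let $\mathcal B$ be the event that $\ell\ge1$ and that deleting the
marked \emph{non-pivotal} edges destroys all crossings. We first show that $\Pr(\mathcal B)\to0$.

Contract each of $\Lf$ and $\Rf$ to a point. When $\ell\ge1$, the pivotal edges cut the cluster
joining these points into $\ell+1$ pieces. By Menger's theorem, the entry point $w$ and exit point
$y$ of each piece either coincide or are joined within the piece by two disjoint open paths. On
$\mathcal B$ there is a piece in which both paths contain a marked edge. Each of the two paths
extends to a crossing that is disjoint from the other. At least one of $w$ and $y$ is an ordinary
vertex, since $\ell\ge1$. So if (ii) holds, both paths have diameter at most $2\eta n$. As they
contain central edges, $w$ and $y$ are both ordinary vertices at distance at least $\eta n$ from
$\Lf\cup\Rf$, and $|w-y|\le\eta n$ by (ii).

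Summing over such $w$ and $y$, and using the BK inequality, Lemma~\ref{lma:tripod}\,\emph{a)}
and~\eqref{eq:bubble}, we obtain
\begin{align*}
\Pr(\mathcal B)&\le o(1)+Ch^2\sum_{w,y}\alpha(w_1)\,\Theta_p(y-w)^2\,\alpha(n-y_1)\\
&\le o(1)+n^{-4}\cdot n^d\cdot n^{-4-(1-\eta)t_0}\cdot n^{1+o(1)}
\,=\,o(1)+n^{-1+\eta t_0+o(1)}.
\end{align*}
This tends to $0$ for $\eta<1/t_0$.

Now delete all marked edges. If $\ell\ge1$, $\mathcal B$ fails and no pivotal edge is marked, then a
crossing survives. Given the configuration, the marks on pivotal edges are independent of
$\mathcal B$. Hence
\[
\Pr\big(1\le\ell\le(1-\delta)\ell_n\big)\le\Pr(\mathcal B)
+(p/p')^{(1-\delta)\ell_n}\,\Pr(\text{a crossing survives}).
\]
The surviving central edges form percolation at level $p'$, and a surviving crossing gives a tripod
of size $1-7\eta$ among them. By~\eqref{eq:tilt} and Lemma~\ref{lma:tripod}\,\emph{b)}, the last
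term is at most $n^{\gamma+o(1)}$, where
\[
\gamma=(1-\delta)\Big(s+\frac{s^2}{2t_0}\Big)-s+7\eta(t_0+s).
\]
This is negative if we choose first $s$ and then $\eta$ small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:piv}\,b)]
Fix small $s,\zeta>0$. Let $q=p(t-s)>p$, $m=m(q)$, $k=(1+\delta)\ell_n$ and
$I=\lceil n^{2-\zeta}\rceil$. For $u,v\in Q_n$, let $\Psi(u,v)$ be the probability that at level $p$
the connection $u\lra v$ holds within $Q_n$ and has at least $k-4I$ pivotal edges. We claim that
\begin{equation}\label{eq:Psi}
\Psi(u,v)\le(p/q)^{k-5I}\,\tau_q(v-u)+CI^{-1}(q-p)\,\big(\tau_q*\Theta_q^2*\tau_q\big)(v-u).
\end{equation}

Given the configuration at level $q$, each of its open edges is open at level $p$ independently with
probability $p/q$. So the first term bounds the probability that the connection has at least $k-5I$
pivotal edges at level $q$ and is present at level $p$.

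In the remaining case, at least $I$ edges $e$ are pivotal at level $p$ but not at level $q$. Take a
$p$-open path from $u$ to $v$. For each such $e$ there is a $q$-open path, disjoint from it, that
joins a vertex $w$ before $e$ to a vertex $y$ after $e$. This detour contains an edge $e'$ with label
in $(p,q]$. We thus find six disjoint $q$-open paths that avoid $e'$: one from $u$ to $w$, one from
$y$ to $v$, and one from each of $w,y$ to each of $e,e'$. By the BK inequality, the expected number
of such $e$ is at most $C(q-p)(\tau_q*\Theta_q^2*\tau_q)(v-u)$. Markov's inequality now
gives~\eqref{eq:Psi}.

We have $(q/p)^{5I}\to1$. So \eqref{eq:Psi}, \eqref{eq:bubble} and
Proposition~\ref{prop:decay}\,\emph{b)} give
\begin{equation}\label{eq:Psisum}
\sum_v\Psi(u,v)\,e^{(1-\zeta)m|v-u|}\le n^{2+o(1)}\big((p/q)^k+n^{-1+\zeta}\big).
\end{equation}

Suppose now that $\ell\ge k$, and number the pivotal edges from $\Lf$ to $\Rf$. Choose one of them,
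$u'u$, with number in $(I,2I]$, and one, $vv'$, with number in $(\ell-2I,\ell-I]$. There are $I^2$
choices. After these two edges are closed, the event defining $\Psi(u,v)$ holds. Moreover, there are
disjoint open paths from $u'$ to $\Lf$ and from $v'$ to $\Rf$, and by pivotality they avoid the
cluster of $u$ in $Q_n$. Each has at least $I$ edges. So by Lemma~\ref{lma:tripod}\,\emph{c)},
outside a negligible event, each reaches distance $n^{1-\zeta}$ from its starting point.

Put $\bar\alpha(r)=\alpha_q(\max(r,n^{1-\zeta}))$. Conditioning on the cluster of $u$ and using the
BK inequality, we get, up to a negligible term,
\[
\Pr(\ell\ge k)\le CI^{-2}\sum_{u'u,\,vv'}\bar\alpha(u'_1)\,\Psi(u,v)\,\bar\alpha(n-v'_1).
\]
For $0\le r\le n$ we have $\bar\alpha(r)\le n^{-2+C\zeta}e^{-mr}$. This follows from~\eqref{eq:KN}
when $r\le\zeta n$, and from Lemma~\ref{lma:tripod}\,\emph{a)} otherwise. Also
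$u_1'+|v-u|+(n-v_1')\ge n-2$. So~\eqref{eq:Psisum} and~\eqref{eq:tilt} give
\begin{align*}
\Pr(\ell\ge k)&\le n^{-4}\cdot n^d\cdot n^{-4}\cdot n^{-(t_0-s)}\cdot n^{2+C\zeta}
\big((p/q)^k+n^{-1}\big)\\
&\le n^{s+C\zeta}\Big(n^{-(1+\delta)(s-s^2/(2t_0))}+n^{-1}\Big).
\end{align*}
Choosing first $s$ and then $\zeta$ small, we conclude that $\Pr(\ell\ge k)\le n^{-c}$ for some
$c>0$. Finally, $\ell\le Cn^d$ always, and by Lemma~\ref{lma:tripod}\,\emph{c)} we have
$\ell\le n^{2+c/2}$ outside a negligible event. Hence
$\E[\ell;\ell\ge k]\le n^{2-c/2}+o(1)=o(\ell_n)$.
\end{proof}

\subsection{Proof of parts \emph{b)} and \emph{c)}}

Let $p$ be in the window. By Russo's formula, Proposition~\ref{prop:piv} and
Lemma~\ref{lma:poisson},
\[
p\,\frac{d}{dp}\Pr_p(f_n=1)=\E\,\ell=(1+o(1))\,\ell_n\Pr(D=1)
=(1+o(1))\,\ell_n\,\lambda(p)e^{-\lambda(p)}.
\]
The left side equals $p\lambda'(p)e^{-\lambda(p)}$, and $\ell_n/p\sim a_n$. Therefore
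\[
\frac{d}{dp}\log\lambda(p)=(1+o(1))\,a_n.
\]
This holds along every sequence in the window, and hence uniformly over $\{p:|\log\lambda(p)|\le M\}$
for each $M$. Integrating from $b_n$, where $\lambda=1$, gives $\lambda(b_n+x/a_n)\to e^x$ for every
$x\in\R$. This is part~\emph{b)}, and part~\emph{c)} follows from Lemma~\ref{lma:poisson}.\qed

\section{Wrapping a torus}\label{s.torus}

In this section we prove Theorem~\ref{thm:torus}. We let $p=p_c-\mu/(Kn^2)$. Unless stated
otherwise, $\mu$ ranges over a compact subset of $(0,\infty)$, on which constants may depend. We
write $v\equiv v'$ for congruence modulo $n$, and put
\[
\mathcal X=\{e_1+nz:z\in\Z^d\setminus\{0\}\}.
\]
By~\eqref{eq:conv}, for every $v$,
\begin{equation}\label{eq:images}
\sum_{v'\equiv v,\ |v'|\ge n/2}\tau^{*k}(v')\le Cn^{2k-d},\qquad k=1,2,3.
\end{equation}
The displacement and the diameter of a path in the torus are defined as those of its lift.

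\subsection{Unfolding the torus}

The first lemma is an instance of a comparison principle of McDiarmid~\cite{McD}.

\begin{lma}\label{lma:lift}
The probability that the torus has an open path from $0$ with displacement $v$ is at most $\tau(v)$.
If the path is required to have diameter at least $r$, the probability is at most $\tau^{[r]}(v)$.
\end{lma}

\begin{proof}
Lift the configuration periodically to $\Z^d$. The event says that one of finitely many paths is
open, and each of these paths contains at most one lift of each torus edge. Pick a torus edge and
replace the common state of its lifts by independent states. Given all other edges, the event is
either decided, or it holds exactly when some edge in a nonempty set of these lifts is open. In the
latter case its conditional probability was $p$ and is now at least $p$. Repeat this for every
torus edge.
\end{proof}

We may thus use the BK inequality on the torus, with each line bounded by $\tau$ or $\tau^{[r]}$. In
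particular, a given vertex lies on an open wrapping cycle with probability at most $Cn^{2-d}$. The
expected number of vertices connected to some open path from $0$ with displacement in $\mathcal X$
is at most $\chi(p)\sum_{x\in\mathcal X}\tau^{*2}(x)\le Cn^{6-d}$. We shall twice meet the product of
these two bounds,
\begin{equation}\label{eq:product}
Cn^{6-d}\cdot Cn^{2-d}=o(n^{2-d}).
\end{equation}
All other errors have the following form.

\begin{df}
An {\bf $r$-fork}, in $\Z^d$ or in the torus, consists of four disjoint open paths
$\gamma_1,\gamma_2,\gamma_2',\gamma_3$, possibly trivial. The path $\gamma_1$ starts at $0$, both
$\gamma_2$ and $\gamma_2'$ start where $\gamma_1$ ends, and $\gamma_3$ starts where $\gamma_2$ ends.
Their displacements $v_1,v_2,v_2',v_3$ satisfy $v_2\equiv v_2'$, $v_2\ne v_2'$ and
$v_1+v_2+v_3\in\mathcal X$. Finally, one of $\gamma_1,\gamma_2',\gamma_3$ has diameter at least
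$r/3$.
\end{df}

\begin{lma}\label{lma:fork}
For fixed $r$ and large $n$, the expected number of quadruples $(v_1,v_2,v_2',v_3)$ realized by an
$r$-fork is at most $Cn^{2-d}(\nabla_{r/3}+n^{6-d})$.
\end{lma}

\begin{proof}
One of $\gamma_1,\gamma_2,\gamma_3$ also has diameter at least $r/3$, because their total
displacement lies in $\mathcal X$. One of $v_2$ and $v_2'$ has norm at least $n/2$. Apply the BK
inequality and sum this displacement over its congruence class, which by~\eqref{eq:images} gives a
factor $Cn^{2-d}$. The other three displacements have a sum congruent to $e_1$, and one of the
corresponding paths has diameter at least $r/3$. They contribute at most
$3\sum_{v\equiv e_1}(\tau^{[r/3]}*\tau*\tau)(v)\le3\nabla_{r/3}+Cn^{6-d}$.
\end{proof}

Let $\Ec$ be the event that the torus cluster of $0$ contains no wrapping cycle, but contains a path
from $0$ with displacement in $\mathcal X$.

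\begin{prop}\label{prop:close}
$\Pr_p(\Ec)=\kappa\sum_{x\in\mathcal X}\tau_p(x)+o(n^{2-d})$.
\end{prop}

\begin{proof}
We use the exploration coupling of~\cite{BS,HH}. Fix $r$, and let $\omega'$ be percolation on
$\Z^d$. We build a torus configuration $\omega$ and a set $\Cc\subseteq\Z^d$, starting from
$\Cc=\{0\}$. At each step choose an edge $uv$ of $\Z^d$ with $u\in\Cc$ whose projection has no state
yet, giving priority to edges contained in $B_r$. Give the projection the state of $uv$ in
$\omega'$. If this state is open and $v$ is not congruent to a vertex of $\Cc$, add $v$ to $\Cc$.
When no such edge is left, give the remaining torus edges independent states.

Then $\omega$ is percolation on the torus, and $\Cc$ projects bijectively onto its cluster of $0$.
The edges by which vertices were added form a spanning tree of $\Cc$ that is open in both
configurations. The cluster $S_r$ of $0$ within $B_r$ is the same in both, and $S_r\subseteq\Cc$.
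The event $\Ec$ holds exactly when $\Cc$ meets $\mathcal X$ and the torus cluster contains no
wrapping cycle.

For $x=e_1+nz\in\mathcal X$, let $H_x$ be the event that $0\lra x$ off $nz+S_r$ in $\omega'$. No two
points of $\Cc$ are congruent. So $\Cc$ contains at most one point of $\mathcal X$, and $x\in\Cc$
implies $H_x$. Summing Lemma~\ref{lma:ends} over the possible values of $S_r$ gives
\[
\sum_{x\in\mathcal X}\Pr(H_x)=\kappa_r\sum_{x\in\mathcal X}\tau_p(x)+o(n^{2-d}).
\]
This sum exceeds $\Pr(\Ec)$ by two error terms, which we now estimate.

\emph{First error: $H_x$ holds, but $x\notin\Cc$.} Take a path in $\omega'$ that realizes $H_x$. Let
$u$ be its last vertex in $\Cc$, let $y$ be the next one, and let $\gamma_3$ be its part from $y$ to
$x$. Then $y$ is congruent to some $y'\in\Cc$. Indeed, if the edge $uy$ was examined, this is the
only reason for which $y$ could have been rejected. If not, another lift of it was examined, and
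that lift has an endpoint in $\Cc$ which cannot be congruent to $u$.

Let $w$ be the branch point of $0$, $u$ and $y'$ in the spanning tree. Let $\gamma_1$ and
$\gamma_2'$ be the tree paths from $0$ to $w$ and from $w$ to $y'$. Let $\gamma_2$ be the tree path
from $w$ to $u$, followed by the edge $uy$. Suppose that $\gamma_1,\gamma_2',\gamma_3$ all had
diameter less than $r/3$. Then $y'\in S_r$ and $|y-x|<r/3$, which for large $n$ forces
$y=y'+nz\in nz+S_r$. This contradicts the choice of the path. So $\omega'$ has an $r$-fork with
$v_1+v_2+v_3=x$.

\emph{Second error: $\Cc$ contains some $x\in\mathcal X$, and the torus cluster contains a wrapping
cycle $\Gamma$.} Let $\gamma$ be the projection of the tree path from $0$ to $x$. If $\Gamma$ and
$\gamma$ share at most one vertex, then a vertex of $\Gamma$ is joined to $\gamma$ by a path, possibly
trivial, that is disjoint from both. The probability of this is bounded by~\eqref{eq:product}.

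Otherwise the common vertices cut $\Gamma$ into edges of $\gamma$ and arcs disjoint from $\gamma$.
As $\Gamma$ wraps, some arc $\gamma_2'$ has a displacement different from that of the segment
$\gamma_2$ of $\gamma$ with the same endpoints. Let $\gamma_1$ and $\gamma_3$ be the parts of
$\gamma$ before and after $\gamma_2$. Suppose that $\gamma_1,\gamma_2',\gamma_3$ all had diameter
less than $r/3$. Then they would connect $0$ to $e_1$ within $B_r$, so that $e_1\in S_r\subseteq\Cc$.
This contradicts $x\in\Cc$. So $\omega$ has an $r$-fork.

By Lemma~\ref{lma:fork}, the two errors add up to at most $Cn^{2-d}(\nabla_{r/3}+o(1))$. Let
$r\to\infty$.
\end{proof}

\subsection{Proof of part \emph{a)}}

Let $W(p)=\Pr_p(f_n=0)$. The edge from $0$ to $e_1$ is closed and pivotal exactly when $\Ec$ holds
and there is no wrapping cycle off the cluster of $0$. Given this cluster, the latter event has
probability at least $W(p)$. It exceeds $W(p)$ by at most the probability that, in an independent
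configuration, some vertex of the cluster lies on a wrapping cycle. By~\eqref{eq:product} and
Russo's formula, applied to the $dn^d$ edges,
\[
-W'(p)=\frac{d\,n^d}{1-p}\Big(W(p)\,\Pr_p(\Ec)+o(n^{2-d})\Big).
\]
Proposition~\ref{prop:decay}\,\emph{a)} and~\eqref{eq:HMS} give
$n^{d-2}\sum_{x\in\mathcal X}\tau_p(x)\to A\sum_{z\ne0}G_\mu(z)$. By~\eqref{eq:K}, we have
$dA\kappa/(1-p_c)=K/2$. So by Proposition~\ref{prop:close}, the function
$W_n(\mu)=W(p_c-\mu/(Kn^2))$ satisfies
\begin{equation}\label{eq:ode}
W_n'(\mu)=\frac12\,W_n(\mu)\sum_{z\ne0}G_\mu(z)+o(1)
\end{equation}
locally uniformly on $(0,\infty)$.

For all $\mu\ge1$ with $p\ge0$, Russo's formula, Lemma~\ref{lma:lift} and~\eqref{eq:HMS} give
\[
0\le W_n'(\mu)\le Cn^{d-2}\sum_{x\in\mathcal X}\tau_p(x)\le Ce^{-c\sqrt\mu}.
\]
As $W(0)=1$, it follows that $W_n(\mu)\to1$ as $\mu\to\infty$, uniformly in $n$. Integrating
\eqref{eq:ode} therefore yields
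\begin{equation}\label{eq:limit}
\Pr\big(Kn^2(p_c-T_n)<\mu\big)=W_n(\mu)\to
\exp\bigg(-\frac12\int_\mu^\infty\sum_{z\ne0}G_{\mu'}(z)\,d\mu'\bigg).
\end{equation}
Inserting the definition of $G_{\mu'}$ gives the formula in the theorem. The limit tends to $0$ as
$\mu\downarrow0$, as we show next, so it is the distribution function of a positive random variable.

\subsection{Proof of part \emph{b)}}

By Poisson summation, $(4\pi s)^{-d/2}\sum_{z\ne0}e^{-|z|^2/4s}=1+O(s^{-d/2})$ as $s\to\infty$. The
integral in the theorem is thus $\log(1/\mu)+\text{const}+o(1)$ as $\mu\downarrow0$, which gives the
second claim.

As $\mu\to\infty$, the $2d$ terms with $|z|=1$ dominate the sum in~\eqref{eq:limit}. For these,
Laplace's method gives
\[
G_\mu(z)\sim\tfrac12(2\pi)^{-(d-1)/2}\mu^{(d-3)/4}e^{-\sqrt\mu}.
\]
Hence $\Pr(Y>\mu)\sim d\int_\mu^\infty G_{\mu'}(e_1)\,d\mu'\sim2d\sqrt\mu\,G_\mu(e_1)$, which is the
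first claim.\qed

\end{document}
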